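\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Ubar}{\overline{U}}

\DeclareMathOperator{\Pic}{Pic}
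\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[Root numbers and the Hilbert property]
{Root numbers and the Hilbert property for del Pezzo surfaces of degree 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume the parity conjecture for elliptic curves over a number field $k$.
For every non-isotrivial del Pezzo surface of degree $1$ over $k$, we prove that almost all quadratic twists have the Hilbert property over $k$.
Over $\QQ$, the same holds for $100\%$ of the surfaces $dy^2=x^3+f(z,w)x+g(z,w)$, ordered by coefficient height.
The theorem on twists extends to elliptic fibrations over $\PP^n$ without isogenies.
For the isotrivial surfaces $y^2=x^3+F(z,w)$, we obtain the Hilbert property up to a $3$-isogeny, under genericity conditions on $F$.
The proofs use no curves on the surface other than the fibres of the anticanonical pencil.
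\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a number field.
A del Pezzo surface of degree $1$ over $k$ is a smooth surface of the form
\begin{equation}\label{eq:X}
X:\quad y^2=x^3+f(z,w)x+g(z,w)\subset\PP(2,3,1,1),
\end{equation}
with $f$ and $g$ binary forms of degrees $4$ and $6$.
It contains the point $(1:1:0:0)$, and in general no second rational point is known to exist.
Conjecturally, rational points are abundant.
Recall that a set of rational points on a variety $V$ is \emph{thin} if, apart from a set which is not Zariski dense, it is covered by the images of $V_i(k)$ under finitely many dominant generically finite morphisms $V_i\to V$ of degree at least $2$, with $V_i$ geometrically integral.
One says that $V$ has the \emph{Hilbert property} if $V(k)$ is not thin.
This is a birational property, and it is stronger than Zariski density.
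Colliot-Th\'el\`ene's conjecture on the Brauer--Manin obstruction predicts that $X$ satisfies weak approximation away from finitely many places, and hence has the Hilbert property \cite[Section~3.5]{Ser}.

The geometric approach to these questions propagates points along curves of genus at most $1$.
Koll\'ar--Mella \cite{KM} proved that $X$ is unirational when its Picard rank is at least $2$.
Salgado--van Luijk \cite{SvL} obtained Zariski density from the existence of a suitable point or singular fibre, and Desjardins--Winter \cite{DW} treated a family with extra automorphisms.
The first surfaces of Picard rank $1$ with the Hilbert property are due to Demeio--Streeter--Winter \cite{DSW}, and the first unirational ones to Cheltsov--Loginov--Orlov--Prokhorov \cite{CLOP}.
Each of these results needs some structure on $X$ which is not known to be present in general.

The arithmetic approach uses the elliptic fibration $(z:w)$, together with the following consequence of the parity conjecture.
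\begin{equation}\tag{$\mathrm P_k$}\label{eq:P}
\text{Elliptic curves over $k$ with root number $-1$ have positive rank.}
\end{equation}
By Dokchitser--Dokchitser \cite[Theorem~1.2]{DD}, this follows from the finiteness of Tate--Shafarevich groups of elliptic curves over number fields.
The fibration is isotrivial precisely when $f=0$.
In that case V\'arilly-Alvarado \cite{VA} proved conditional Zariski density over $\QQ$ for a large class of sextics $g$, and Diao \cite{Diao} enlarged the class and showed that both root numbers occur with positive density.
When $f\ne0$, the variation results of Helfgott \cite{Hel} and Desjardins \cite{Des} rest on Chowla's conjecture and the squarefree conjecture for the factors of
\[
\Delta=4f^3+27g^2.
\]
For a general surface this form is irreducible of degree $12$, and both conjectures are open.

In this paper we deduce the Hilbert property over the ground field from \eqref{eq:P} alone.
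The price is that we must allow a quadratic twist
\begin{equation}\label{eq:Xd}
X^d:\quad dy^2=x^3+f(z,w)x+g(z,w).
\end{equation}
Let $\cO$ be the ring of integers of $k$, and put
\[
B(H)=\{d\in\cO\setminus\{0\}:|\sigma(d)|\le H\text{ for all }\sigma:k\to\CC\}.
\]
A statement holds for \emph{almost all} $d$ if it fails for only $o(\#B(H))$ elements of $B(H)$ as $H\to\infty$.

\begin{theorem}\label{thm:twists}
Let $k$ be a number field satisfying \eqref{eq:P}, and let $X$ be any del Pezzo surface \eqref{eq:X} over $k$ with $f\ne0$.
Then $X^d$ has the Hilbert property over $k$ for almost all $d$.
\end{theorem}

Nothing is assumed about the rational points, the Picard group or the discriminant of $X$.
The proof is uniform enough that $f$ and $g$ may vary along with $d$.
Let $S(H)$ be the set of triples $(d,f,g)$ in which $d$ and the twelve coefficients of $f$ and $g$ are integers of absolute value at most $H$.

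\begin{theorem}\label{thm:box}
Assume \eqref{eq:P} for $k=\QQ$.
For all but $o(H^{13})$ triples in $S(H)$, the equation \eqref{eq:Xd} defines a del Pezzo surface of degree $1$ with the Hilbert property over $\QQ$.
\end{theorem}

Theorem~\ref{thm:twists} is a case of a result in all dimensions.
For an elliptic curve $E$ over $k(t_1,\ldots,t_n)$, let $\cE^d$ be a variety fibred over an open subset of $\PP^n$ whose generic fibre is the twist $E^d$.

\begin{theorem}\label{thm:general}
Let $k$ be a number field satisfying \eqref{eq:P}.
Let $E$ be an elliptic curve over $k(t_1,\ldots,t_n)$ with nonconstant $j$-invariant and with no isogeny of prime degree over $\kbar(t_1,\ldots,t_n)$.
Then $\cE^d$ has the Hilbert property over $k$ for almost all $d$.
\end{theorem}

The isogeny condition holds whenever $j$ is nonconstant with only simple poles; see Lemma~\ref{lem:isogeny}.
Thus the theorem covers general Weierstrass K3 surfaces, Calabi--Yau threefolds and surfaces of Kodaira dimension $1$.
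For almost all twists of these varieties, it gives a conditional answer to the question of Corvaja--Zannier \cite{CZ} on the Hilbert property for simply connected varieties.

The remaining del Pezzo surfaces of degree $1$ are
\[
X_F:\quad y^2=x^3+F(z,w),
\]
with $F$ a separable sextic.
They carry a $3$-isogeny to $X_{-27F}$.
Using the main theorem of \cite{Diao}, we prove the following.

\begin{theorem}\label{thm:j0}
Let $F\in\ZZ[z,w]$ be a separable sextic, and suppose that some closed point of $\{F=0\}\subset\PP^1_\QQ$ has residue field not containing $\sqrt{-3}$.
Suppose that both $Y=X_F$ and $Y=X_{-27F}$ satisfy
\begin{equation}\label{eq:Pic}
\Pic Y\cong\ZZ,\qquad H^1(\QQ,\Pic Y_{\overline\QQ})=0.
\end{equation}
If \eqref{eq:P} holds for elliptic curves over $\QQ$ with $j$-invariant $0$, then at least one of $X_F$ and $X_{-27F}$ has the Hilbert property.
\end{theorem}

\begin{remark}
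We do not settle the density problem for every del Pezzo surface of degree $1$.
All four theorems are conditional, and Theorem~\ref{thm:twists} does not decide the case of any prescribed $d$.
It does come with explicit quadruples of twists of which at least one has the Hilbert property; see Proposition~\ref{prop:four}.
The recent preprint \cite{G2} describes the finiteness of Tate--Shafarevich groups as established.
That would make our theorems unconditional, but we have not seen a proof and do not assume it.
\end{remark}

We outline the argument.
Suppose that finitely many covers account for the rational points.
As in the work of Corvaja--Zannier \cite{CZ} and Demeio \cite{Dem}, Faltings' theorem disposes of covers which ramify on the generic fibre.
The others restrict to twisted isogenies, and in \cite{CZ,Dem,DSW} they are handled by a second family of curves.
We have no such family.
Instead, we show that the nontrivially twisted ones have no local points above suitably chosen $t\in\PP^1(k)$.
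The fibres above these $t$ must then have rank $0$.

To reach a contradiction we need one such fibre with root number $-1$.
We cannot control a single root number, but the product of four root numbers, for twists whose product is a square, depends on only finitely many places.
A cancellation of this kind over biquadratic fields appears in Dokchitser--Dokchitser \cite{DDmod}.
It follows that the exceptional twists avoid certain multiplicative patterns, and an argument in the manner of Daboussi and K\'atai \cite{Kat} shows that they have density zero.

\subsection*{Notation}

For a prime $\fp$ of $k$, we write $k_\fp$, $\cO_\fp$, $\FF_\fp$, $v_\fp$ and $\Nm\fp$ for the completion, its valuation ring, the residue field, the valuation and the norm.
The absolute Galois group of $k$ is $G_k$, and cohomology is \'etale.
We put $K=k(t_1,\ldots,t_n)$.
Given $E/K$, we fix a dense open set $U\subset\PP^n_k$ over which $E$ extends to an elliptic scheme $\cE\to U$, and write $\Ubar=U_{\kbar}$.
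The fibre over $t$ is $E_t$.
For $d\in k^\times$, the twist $\cE^d$ is an elliptic scheme over the same $U$.

\section{Root number formulas}\label{sec:local}

The root number of an elliptic curve $A/k$ is the product $W(A)=\prod_vW_v(A)$ of its local root numbers.
Fix $d_1,\ldots,d_4\in k^\times$ whose product is a square.
For a place $v$ and an elliptic curve $A/k_v$, put
\[
\rho_v(A)=\prod_{i=1}^4W_v(A^{d_i}).
\]

\begin{lemma}\label{lem:rho}
The function $\rho_v$ has the following properties.
\begin{enumerate}
\item It is locally constant in the Weierstrass coefficients of $A$.
\item If $\fp\nmid2$ and every $v_\fp(d_i)$ is even, then $\rho_\fp(A)=1$ for all $A$.
\item Suppose that $\fp\nmid6$ and that the $d_i$ represent the four classes of $k_\fp^\times/k_\fp^{\times2}$.
Then $\rho_\fp(A)=1$ if $A$ has good reduction, and $\rho_\fp(A)=-1$ if $v_\fp(j(A))<0$.
\end{enumerate}
\end{lemma}

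\begin{proof}
Local root numbers equal $-1$ at infinite places, and are locally constant at finite places \cite[Proposition~3.3]{DD}.
This gives (1).

In (2), the classes of the $d_i$ lie in a group of order $2$ and have trivial product.
The four twists are therefore isomorphic in pairs over $k_\fp$.

For (3) we use Rohrlich's formulas \cite[Theorem~2]{Roh}.
Let $\epsilon$ be the quadratic residue symbol of $-1$ modulo $\fp$.
If $A$ has good reduction, its two unramified twists have root number $1$ and its two ramified twists have root number $\epsilon$.
If $v_\fp(j(A))<0$, then one twist is split multiplicative, one is nonsplit multiplicative, and two are additive.
Their root numbers are $-1$, $1$, $\epsilon$ and $\epsilon$.
\end{proof}

Part (2) holds whatever the reduction of $A$ may be.
For this reason we never need to factorise the values of $\Delta$.

\section{Thin sets in elliptic fibrations}\label{sec:thin}

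In this section $E$ is any elliptic curve over $K$.

\subsection{Negligible sets}

Let $\mu_\fp$ be the probability measure on $\PP^n(k_\fp)$ invariant under $\mathrm{GL}_{n+1}(\cO_\fp)$.

\begin{definition}
A set $T\subset\PP^n(k)$ is \emph{sifted} if there are compact open sets $\Theta_\fp\subset\PP^n(k_\fp)$, possibly empty, such that
\[
T\cap\Theta_\fp=\emptyset\quad\text{for all }\fp,
\qquad
\sum_\fp\mu_\fp(\Theta_\fp)=\infty.
\]
A finite union of sifted sets is \emph{negligible}.
\end{definition}

\begin{lemma}\label{lem:negligible}
Negligible sets have the following properties.
\begin{enumerate}
\item Every thin subset of $\PP^n(k)$ is negligible.
\item If $T$ is negligible and $S$ is a finite set of places, then $U(k)\setminus T$ is dense in $\prod_{v\in S}U(k_v)$.
\item If $T\subset\PP^1(\QQ)$ is negligible, then only $o(H^2)$ coprime pairs $1\le a,b\le H$ satisfy $(a:b)\in T$.
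\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem~3.6.2]{Ser}, for each thin set there are a constant $c<1$ and a set of primes $\fp$ of positive density modulo which it occupies at most $c\Nm\fp^n+O(\Nm\fp^{n-1/2})$ residue classes.
The omitted classes give (1).

For (2), assign distinct primes $\fp\notin S$ with $\Theta_\fp\ne\emptyset$ to the sifted pieces of $T$, and apply weak approximation on $U$.

For (3) we may take $T$ sifted.
Coprime pairs are equidistributed in $\PP^1(\ZZ/N\ZZ)$ for every $N$.
The upper density of the pairs in question is therefore at most $\prod_p(1-\mu_p(\Theta_p))=0$.
\end{proof}

\subsection{Ramified classes}

An isogeny $\psi:E'\to E$ over $K$ extends to an isogeny $\cE'\to\cE$ over $U$, with finite \'etale kernel $M$.
For $t\in U(k)$ and $P\in E_t(k)$, let $\delta_\psi(P)\in H^1(k,M_t)$ be the class of the torsor $\psi^{-1}(P)$.
We call $\psi$ \emph{minimal} if its kernel is a simple Galois module over $K$.
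In that case $M$ is killed by a prime $\ell$.
Either $\psi$ has degree $\ell$, or it is isomorphic to multiplication by $\ell$ on $E$.

The next lemma uses the familiar fact that geometric ramification produces ramified specialisations; compare \cite[Th\'eor\`eme~2.1.1]{Har} for Brauer classes.

\begin{lemma}\label{lem:ramified}
Let $\psi$ be a minimal isogeny with kernel $M$.
Let $U_0\subset U$ be a dense open set, and suppose that $\xi\in H^1(U_0,M)$ does not extend to $U$.
Then
\[
T=\{t\in U_0(k):\xi(t)\in\delta_\psi(E_t(k))\}
\]
is sifted.
\end{lemma}

\begin{proof}
Let $Z$ be the normalisation of $U$ in a torsor representing $\xi$.
If $Z$ were \'etale over $U$, the torsor structure would extend to it.
By purity of the branch locus, $Z\to U$ is therefore ramified along a prime divisor $D$.

The inertia group at $D$ is procyclic and acts trivially on $M$.
Hence a generator acts on the torsor by a nonzero translation, all of whose orbits have length $\ell$.
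Every point of $Z$ above the generic point of $D$ thus has ramification index $\ell$.
The semilocal ring of $Z$ at these points is a product of principal ideal domains.
Consequently there are an affine open set $V\subset U$, meeting $D$ in a nonempty smooth divisor with equation $h=0$, and functions $u,s$ on $Z_V$ such that
\begin{equation}\label{eq:power}
h=us^\ell,\qquad u\text{ invertible}.
\end{equation}
Spread out $V\subset\PP^n$, the finite morphism $Z_V\to V$, the smooth divisor $h=0$, the identity \eqref{eq:power} and the \'etale isogeny $\psi$ over some ring $\cO[1/N]$.
For $\fp\nmid N$, put
\[
\Theta_\fp=\{t\in V(\cO_\fp):v_\fp(h(t))=1\}.
\]
Suppose that $\fp$ is large and splits completely in a number field over which the components of $D_{\kbar}$ are defined.
The Lang--Weil estimate gives $\gg\Nm\fp^{n-1}$ points on $h=0$ over $\FF_\fp$.
By smoothness, $\mu_\fp(\Theta_\fp)\gg1/\Nm\fp$.
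The sum of these measures therefore diverges.

Let $t\in U_0(k)\cap\Theta_\fp$.
A point of $Z_t$ over an unramified extension of $k_\fp$ would be integral, and \eqref{eq:power} would give $\ell\mid v_\fp(h(t))$.
So there is no such point.
On the other hand, every $P\in E_t(k)$ extends over $\cO_\fp$, and $\psi^{-1}(P)$ is finite \'etale over that ring.
Hence $\xi(t)\ne\delta_\psi(P)$, and $t\notin T$.
\end{proof}

\subsection{The fibres of a thin set}

\begin{proposition}\label{prop:thin}
Let $\Omega\subset\cE(k)$ be thin.
There are a negligible set $T$, finitely many minimal isogenies $\psi_i:E_i\to E$, not necessarily distinct, and classes $\xi_i\in H^1(U,\ker\psi_i)$ with the following property.
For every $t\in U(k)\setminus T$, all but finitely many $P\in\Omega\cap E_t(k)$ satisfy
\[
\delta_{\psi_i}(P)=\xi_i(t)\quad\text{for some }i.
\]
\end{proposition}

The point is that the classes $\xi_i$ live on $U$, which does not depend on $\Omega$.

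\begin{proof}
The conclusion is stable under finite unions.
It holds for a proper closed subset of $\cE$, since this meets $E_t$ in a finite set for all $t$ in a dense open subset of $U$.
We may therefore assume that $\Omega$ is the image of $V(k)$, where $V$ is geometrically integral and $V\to\cE$ is dominant and generically finite of degree at least $2$.
We may also shrink $V$.

Let $K'$ be the algebraic closure of $K$ in $k(V)$.
If $K'\ne K$ then, after shrinking, $V\to U$ factors through a geometrically integral variety with function field $K'$.
The image of $V(k)$ in $U(k)$ is then thin, and we take it for $T$.

Suppose that $K'=K$.
Then $k(V)$ is the function field of a smooth projective geometrically integral curve $C/K$, with a finite map $\phi:C\to E$ of degree at least $2$.
Spread this out to a smooth proper family over a dense open set $U_0\subset U$.
We may assume that $V$ is open in that family, and we include $(U\setminus U_0)(k)$ in $T$.
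If $C$ has genus at least $2$, then each $C_t(k)$ is finite by Faltings' theorem, and we are done.

Otherwise $C$ has genus $1$.
It is a torsor under its Jacobian $J$, and $\phi$ is equivariant for an isogeny $J\to E$ with kernel $N\ne0$.
Choose a maximal proper Galois submodule $N'\subset N$.
Then $\phi$ factors through $C'=C/N'$, which is a torsor under $E'=J/N'$, and the induced isogeny $\psi:E'\to E$ is minimal.
Let $M$ be its kernel.
The fibre $Z$ of $C'\to E$ over the origin is an $M$-torsor.
After shrinking $U_0$, all of this extends over $U_0$, and we put $\xi=-[Z]\in H^1(U_0,M)$.

If $c\in C'_t(k)$ maps to $P\in E_t(k)$, then $Q\mapsto c+Q$ is an isomorphism of torsors $\psi^{-1}(-P)\to Z_t$.
Thus $\delta_\psi(P)=\xi(t)$.
If $\xi$ extends to $U$, we keep the pair $(\psi,\xi)$.
If not, Lemma~\ref{lem:ramified} shows that $C'_t(k)$ is empty for $t$ outside a sifted set, which we add to $T$.
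\end{proof}

\section{Coverings of quadratic twists}\label{sec:coverings}

Until the end of Section~\ref{sec:main}, we consider curves $E$ satisfying the hypotheses of Theorem~\ref{thm:general}.
We first check that these include the curves we want.

\begin{lemma}\label{lem:isogeny}
If $j(E)$ is nonconstant and its polar divisor on $\PP^n$ is reduced, then $E$ has no isogeny of prime degree over $\kbar(t_1,\ldots,t_n)$.
This applies to the generic fibre of every del Pezzo surface \eqref{eq:X} with $f\ne0$.
\end{lemma}

\begin{proof}
An isogeny of degree $\ell$ would factor $j$ through a dominant rational map from $\PP^n$ to $X_0(\ell)$, which must then have genus $0$.
This map takes every value along some divisor.
Since $X_0(\ell)$ has a cusp of width $\ell$, the function $j$ would have a pole of order divisible by $\ell$.

On a del Pezzo surface of degree $1$ all anticanonical curves are integral.
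The singular fibres therefore have type $\mathrm I_1$ or $\mathrm{II}$, and $j$ has only simple poles.
If $j$ is constant, then all singular fibres have type $\mathrm{II}$, so $j=0$ and $f=0$.
\end{proof}

The absence of isogenies gives $H^0(\Ubar,\cE[\ell])=0$ for every prime $\ell$.
Let $\chi_d$ be the quadratic character attached to $d\in k^\times$.
The Hochschild--Serre spectral sequence yields an injection
\begin{equation}\label{eq:HS}
H^1(U,\cE^d[\ell])\hookrightarrow
\bigl(H^1(\Ubar,\cE[\ell])\otimes\chi_d\bigr)^{G_k}.
\end{equation}
In particular the group
\[
\Xi=H^1(U,\cE[2])=H^1(U,\cE^d[2])
\]
is finite.
It does not depend on $d$.

\begin{definition}\label{def:good}
A prime $\fp\nmid6$ is \emph{good} if the following conditions hold.
\begin{enumerate}
\item For every prime $\ell$ with $\fp\nmid\ell$, the module $H^1(\Ubar,\cE[\ell])$ is unramified at $\fp$.
\item There is a point $t\in U(k_\fp)$ for which $E_t$ has good reduction.
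\item For each nonzero $\xi\in\Xi$, there is a nonempty open set of $t\in U(k_\fp)$ for which $E_t$ has good reduction and $\xi(t)\in H^1(k_\fp,E_t[2])$ is unramified and nonzero.
\end{enumerate}
A good prime is \emph{polar} if $v_\fp(j(E_t))<0$ for some $t\in U(k_\fp)$.
An element $d\in k^\times$ is \emph{admissible} if it has odd valuation at $4\#\Xi+[k:\QQ]$ or more good primes.
\end{definition}

\begin{lemma}\label{lem:good}
Good and polar primes exist as follows.
\begin{enumerate}
\item All but finitely many primes are good.
There is a finite Galois extension $k_1/k$ such that every good prime which splits completely in $k_1$ is polar.
\item There is an absolute constant $p_0\ge5$ with the following property.
Let $k=\QQ$, let $f,g$ in \eqref{eq:X} have integer coefficients with $\Delta$ separable, and take $U=\{\Delta\ne0\}\subset\PP^1$.
Then $\#\Xi\le2^{20}$.
Every prime $p\ge p_0$ modulo which $\Delta$ is separable is good, and it is polar if $\Delta$ has a zero in $\PP^1(\FF_p)$.
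\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fp\nmid6$.
Suppose that $U_{k_\fp}$ has a model $\pi:\cU\to\Spec\cO_\fp$ which is the complement of a relative normal crossings divisor in a smooth proper scheme, and that $\cE$ extends to an elliptic scheme over $\cU$.
By resolution of singularities and spreading out, this is so for all but finitely many $\fp$.
In (2) it is so whenever $\Delta$ is separable modulo $p$.

Let $\fp\nmid\ell$.
The sheaf $\cE[\ell]$ is tame along the boundary, whose generic points have characteristic $0$.
By the specialisation theorem for tame sheaves, the sheaves $R^i\pi_*\cE[\ell]$ are locally constant and commute with base change; see \cite[Th.~finitude, Appendice]{SGA} or \cite[Section~4.7]{Katz}.
This gives condition (1) of Definition~\ref{def:good}.

Take $\ell=2$.
Then $\pi_*\cE[2]=0$, and the Leray spectral sequence gives
\[
H^1(\cU,\cE[2])=H^0(\cO_\fp,R^1\pi_*\cE[2])=H^1(U_{k_\fp},\cE[2]).
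\]
Hence a nonzero $\xi\in\Xi$ extends to a torsor $Z\to\cU$ of degree $4$.
By \eqref{eq:HS} and base change, $Z$ is nontrivial on the geometric special fibre.
Consider the geometric monodromy group of $Z$ on that fibre, as a subgroup of $\FF_2^2\rtimes\mathrm{GL}_2(\FF_2)=S_4$.
Its linear part fixes no nonzero vector, so its order is divisible by $3$.
It fixes none of the four points, so it is transitive.
It therefore contains $A_4$.
Both cosets of $A_4$ contain an element without fixed points.

By Chebotarev's theorem over $\FF_\fp$, if $\Nm\fp$ is large then some point of $\cU(\FF_\fp)$ has no $\FF_\fp$-point of $Z$ above it.
Its lifts to $\cU(\cO_\fp)$ give condition (3).
Condition (2) holds as soon as $\cU(\FF_\fp)\ne\emptyset$.
The required size of $\Nm\fp$ depends only on $\cE$, since the Lang--Weil estimates are applied to the reductions of finitely many fixed covers.
In case (2) it is absolute by Weil's bound, since the Galois closure of $Z$ is a tame cover of $\PP^1$ of degree at most $24$ with at most $12$ branch points.
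In that case Euler's formula also gives $\dim H^1(\Ubar,\cE[2])=2(12-2)=20$.

It remains to find polar primes.
Choose a point of $\PP^n(\kbar)$ at which $1/j$ is regular and vanishes, and a finite Galois extension $k_1$ over which it is defined.
If $\fp$ splits completely in $k_1$, the point is defined over $k_\fp$, and nearby points $t\in U(k_\fp)$ have $v_\fp(j(E_t))<0$.
In case (2), a simple zero of $\Delta$ modulo $p$ lifts to $\PP^1(\QQ_p)$.
The form $f$ does not vanish at a simple zero of $\Delta$, so the lift is a pole of $j$.
\end{proof}

The primes dividing $d$ now deal with the classes left over by Proposition~\ref{prop:thin}.
We write $\delta_\ell$ for $\delta_\psi$ when $\psi$ is multiplication by $\ell$.

\begin{lemma}\label{lem:kill}
Let $d\in k^\times$.
\begin{enumerate}
\item If $d$ is admissible, then $H^1(U,\cE^d[\ell])=0$ for every odd prime $\ell$.
\item Let $\fq$ be a good prime with $v_\fq(d)$ odd, and let $0\ne\xi\in\Xi$.
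There is a nonempty open set of $t\in U(k_\fq)$ for which $\xi(t)\notin\delta_2(E_t^d(k_\fq))$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $[k:\QQ]$ primes divide $\ell$.
So in (1) there is a good prime $\fq\nmid\ell$ with $v_\fq(d)$ odd.
Some element of the inertia group at $\fq$ acts as $-1$ on $H^1(\Ubar,\cE[\ell])\otimes\chi_d$.
Hence the right-hand side of \eqref{eq:HS} vanishes.

For (2) we use a lemma of Mazur--Rubin \cite[Lemma~2.11]{MR}.
It states that if $\fq\nmid2$, if $A/k_\fq$ has good reduction and if $v_\fq(d)$ is odd, then $\delta_2(A(k_\fq))\cap\delta_2(A^d(k_\fq))=0$.
The first group is the unramified subgroup of $H^1(k_\fq,A[2])$.
We may therefore take the open set in Definition~\ref{def:good}(3).
\end{proof}

\section{The Hilbert property for almost all twists}\label{sec:main}

\subsection{Four twists}

\begin{proposition}\label{prop:four}
Assume \eqref{eq:P}.
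Let $d_1,\ldots,d_4\in k^\times$ be admissible, with square product.
Suppose that they represent the four classes of $k_\fp^\times/k_\fp^{\times2}$ for some polar prime $\fp$.
Then at least one of the varieties $\cE^{d_i}$ has the Hilbert property.
\end{proposition}

\begin{proof}
Suppose that all four sets $\cE^{d_i}(k)$ are thin.
Apply Proposition~\ref{prop:thin} to each of them, and let $T$ be the union of the four negligible sets.
Since $E$ has no geometric isogeny of prime degree, every minimal isogeny that occurs is multiplication by a prime.

Let $S$ consist of the infinite places, the primes above $2$, and the primes at which some $d_i$ has odd valuation.
Then $\fp\in S$.
By admissibility we can choose distinct good primes $\fq_{i,\xi}\ne\fp$, for $1\le i\le4$ and $0\ne\xi\in\Xi$, such that $d_i$ has odd valuation at $\fq_{i,\xi}$.
For each $v\in S\setminus\{\fp\}$, use Lemma~\ref{lem:rho}(1) to choose a nonempty open set $I_v\subset U(k_v)$ on which $\rho_v(E_t)$ is constant.
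For $v=\fq_{i,\xi}$, take it inside the set given by Lemma~\ref{lem:kill}(2) for $d_i$ and $\xi$.

Since $\fp$ is polar, Lemma~\ref{lem:rho}(3) shows that $\rho_\fp(E_t)$ takes both signs on $U(k_\fp)$.
Choose a nonempty open set $I_\fp$ so that $\prod_{v\in S}\rho_v=-1$ on $\prod_{v\in S}I_v$.
Lemma~\ref{lem:negligible}(2) provides a point $t\in U(k)\setminus T$ lying in every $I_v$.
By Lemma~\ref{lem:rho}(2),
\[
\prod_{i=1}^4W(E_t^{d_i})=\prod_{v\in S}\rho_v(E_t)=-1.
\]
Hence, by \eqref{eq:P}, the group $\Gamma=E_t^{d_i}(k)$ has positive rank for some $i$.

Since $t\notin T$, all but finitely many $P\in\Gamma$ satisfy one of finitely many equations
\[
\delta_\ell(P)=\xi(t),\qquad \xi\in H^1(U,\cE^{d_i}[\ell]).
\]
If $\xi\ne0$, then $\ell=2$ by Lemma~\ref{lem:kill}(1), and the equation has no solution by the choice of $t$ at $\fq_{i,\xi}$.
If $\xi=0$, the equation says that $P\in\ell\Gamma$.
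Thus $\Gamma$ is the union of a finite set and finitely many subgroups $\ell\Gamma$.
Choose a surjection $h:\Gamma\to\ZZ$.
The infinitely many $P$ with $h(P)$ prime to all these $\ell$ lie in none of the subgroups, a contradiction.
\end{proof}

\subsection{A density lemma}

Let $Q\subset\cO$ be a finite nonempty set of generators of distinct prime ideals, with $|\sigma(q)|\ge1$ for all $q\in Q$ and all $\sigma:k\to\CC$.
Put
\[
L=\sum_{q\in Q}\frac1{\Nm(q)}.
\]
By the unit theorem, every principal ideal of large norm has a generator of this kind.
Principal primes have positive density.
Hence $L$ can be made arbitrarily large, even after excluding finitely many primes.
For $\cD\subset\cO\setminus\{0\}$, put
\[
\cD_{q,q'}=\{m\in\cO:qm\in\cD,\ q'm\in\cD\}.
\]

\begin{lemma}\label{lem:density}
As $H\to\infty$ with $Q$ fixed, we have
\[
\frac{\#(\cD\cap B(H))}{\#B(H)}
\le\frac6L+\frac2L\sum_{\substack{q,q'\in Q\\q\ne q'}}
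\frac{\#(\cD_{q,q'}\cap B(H))}{\#B(H)}+o(1),
\]
uniformly in $\cD$.
\end{lemma}

\begin{proof}
Let $\omega(d)$ be the number of $q\in Q$ dividing $d$.
The elements of $B(H)$ become equidistributed modulo any fixed ideal.
So in the limit $\omega$ has mean $L$ and variance at most $L$.
By Chebyshev's inequality, $\omega(d)<L/2$ for a proportion at most $4/L+o(1)$ of $B(H)$.

Let $r(m)=\#\{q\in Q:qm\in\cD\}$.
If $qm\in B(H)$, then $m\in B(H)$.
Therefore
\[
\sum_{d\in\cD\cap B(H)}\omega(d)
\le\sum_{m\in B(H)}r(m)
\le\#B(H)+\sum_{m\in B(H)}r(m)(r(m)-1).
\]
The last sum is $\sum_{q\ne q'}\#(\cD_{q,q'}\cap B(H))$.
Dividing by $L/2$ bounds the number of $d\in\cD\cap B(H)$ with $\omega(d)\ge L/2$.
\end{proof}

We apply this to the exceptional set
\begin{equation}\label{eq:D}
\cD=\{d\in\cO\setminus\{0\}:d\text{ is admissible and }\cE^d(k)\text{ is thin}\}.
\end{equation}

\begin{lemma}\label{lem:parity}
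Assume \eqref{eq:P}, and let $\cD$ be as in \eqref{eq:D}.
If $\fp$ is polar and $qq'$ is a nonsquare unit at $\fp$, then the parity of $v_\fp(m)$ is constant on $\cD_{q,q'}$.
\end{lemma}

\begin{proof}
Suppose that $m,m'\in\cD_{q,q'}$ have valuations of different parity.
Then $qm$, $q'm$, $qm'$ and $q'm'$ lie in $\cD$, have square product, and represent the four square classes at $\fp$.
This contradicts Proposition~\ref{prop:four}.
\end{proof}

For any finite set of primes $\fp$, the parities of the $v_\fp(m)$ are asymptotically independent on $B(H)$, and $v_\fp(m)$ is odd with density $1/(\Nm\fp+1)$.
Prescribing these parities therefore leaves a set of density at most
\begin{equation}\label{eq:pattern}
\prod_\fp\Bigl(1-\frac1{\Nm\fp+1}\Bigr).
\end{equation}

\subsection{Twists of a fixed fibration}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:twists}]
By Lemma~\ref{lem:good}(1), the sum of $1/(\Nm\fp+1)$ over good primes diverges.
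Hence almost all $d$ are admissible, and it suffices to show that the set $\cD$ in \eqref{eq:D} has density zero.

Take $k_1$ as in Lemma~\ref{lem:good}(1), and choose $Q$ to consist of primes unramified in $k_1$.
For distinct $q,q'\in Q$, the field $k(\sqrt{qq'})$ is ramified at $q$ and so is not contained in $k_1$.
By Chebotarev's theorem, a set of primes of positive density split completely in $k_1$ and are inert in $k(\sqrt{qq'})$.
Lemma~\ref{lem:parity} applies to all but finitely many of them.
The product \eqref{eq:pattern} over these primes diverges to $0$, so $\cD_{q,q'}$ has density zero.

By Lemma~\ref{lem:density}, the upper density of $\cD$ is at most $6/L$.
Letting $L\to\infty$ proves Theorem~\ref{thm:general}.
Theorem~\ref{thm:twists} follows by Lemma~\ref{lem:isogeny}.
\end{proof}

\subsection{Almost all surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
The discriminant of $\Delta$ is a nonzero polynomial in the coefficients of $f$ and $g$, also modulo any $p\ge5$, as the example $(f,g)=(z^4,w^6)$ shows.
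We may therefore discard the triples with $d=0$ or $\Delta$ inseparable.
The others define del Pezzo surfaces with $f\ne0$, to which Lemmas~\ref{lem:isogeny} and~\ref{lem:good}(2) apply.
Moreover, $\Delta$ is separable for a proportion $1-O(1/p)$ of the pairs $(f,g)$ modulo $p$.

For $p\ge p_0$, consider the condition that $v_p(d)=1$ and $\Delta$ is separable modulo $p$.
These congruence conditions are independent, and the sum of their densities diverges.
So all but $o(H^{13})$ triples satisfy at least $2^{22}+1$ of them.
For such triples $d$ is admissible.

Write $\cD(f,g)$ for the set \eqref{eq:D}, taken to be empty when $\Delta$ is inseparable.
It remains to show that the average over $(f,g)$ of $\#(\cD(f,g)\cap B(H))/\#B(H)$ tends to $0$.

Let $\alpha_p$ be the proportion of pairs $(f,g)$ modulo $p$ for which $\Delta$ is separable and has a zero in $\PP^1(\FF_p)$.
The equation $4A^3+27B^2=0$ has $p$ solutions in $\FF_p^2$.
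Hence the $p+1$ events $\Delta(t)=0$, for $t\in\PP^1(\FF_p)$, have probability $1/p$ and are pairwise independent.
By the Cauchy--Schwarz inequality, one of them occurs with probability at least $1/2$.
After enlarging $p_0$, we thus have $\alpha_p\ge1/3$ for $p\ge p_0$.

Fix a finite set $Q$ of positive primes, distinct $q,q'\in Q$, and a bound $Y$.
Apply Lemma~\ref{lem:parity} and \eqref{eq:pattern} at the polar primes $p\le Y$ supplied by Lemma~\ref{lem:good}(2).
There are only finitely many parity patterns at these primes, so the convergence to their densities is uniform in $(f,g)$.
Averaging over $(f,g)$ with the Chinese remainder theorem, we find that the mean of $\#(\cD(f,g)_{q,q'}\cap B(H))/\#B(H)$ is at most
\[
\prod_{\substack{p_0\le p\le Y\\ (qq'/p)=-1}}
\Bigl(1-\frac{\alpha_p}{p+1}\Bigr)+o(1).
\]
The product tends to $0$ as $Y\to\infty$.
Now average Lemma~\ref{lem:density} over $(f,g)$.
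The exceptional triples have upper density at most $6/L$, and $L$ is arbitrarily large.
\end{proof}

\section{The \texorpdfstring{$j=0$}{j=0} family}\label{sec:j0}

Here $k=\QQ$ and $U=\{F\ne0\}\subset\PP^1$.
Let $E$ and $E'$ be the generic fibres of $X_F$ and $X_{-27F}$.
There are dual isogenies $\psi:E'\to E$ and $\psi':E\to E'$ of degree $3$.
Since $j$ is constant there are no polar primes, and we use the following result in their place.
Diao \cite[Theorem~1.1(i)]{Diao} proves that, under the residue field hypothesis of Theorem~\ref{thm:j0}, the curve $y^2=x^3+F(a,b)$ has root number $-1$ for a positive proportion of the coprime pairs $1\le a,b\le H$.

\begin{lemma}\label{lem:j0}
Up to isomorphism, the minimal isogenies onto $E$ are $\psi$ and the multiplications by primes $\ell\ne3$.
If \eqref{eq:Pic} holds for both surfaces, then $H^1(U,M)=0$ for each of their kernels $M$.
The same statements hold for $E'$, with $\psi'$ in place of $\psi$.
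\end{lemma}

\begin{proof}
A generator of inertia at a zero of $F$ acts on $E[\ell]\cong\ZZ[\zeta]/\ell$ as a primitive sixth root of unity $\zeta$.
If $\ell\equiv2\pmod3$, it preserves no line.
If $\ell\equiv1\pmod3$, it preserves two lines, and they are exchanged by any Galois element which moves $\sqrt{-3}$.
If $\ell=3$, it preserves only $\ker\psi'$.
Passing to dual isogenies gives the first assertion.

Since $1-\zeta$ is a unit, $H^0(\Ubar,\cE[\ell])=0$ for every $\ell$.
Euler's formula then gives $\dim H^1(\Ubar,\cE[\ell])=2(6-2)=8$.
Let $\Lambda=E(\overline\QQ(t))$.
By the Shioda--Tate sequence \cite[Theorem~1.3]{Shi}, it is isomorphic as a Galois module to the orthogonal complement of the canonical class in $\Pic X_{F,\overline\QQ}$.
Thus $\Lambda$ is free of rank $8$, and $\Pic X_{F,\overline\QQ}\cong\ZZ\oplus\Lambda$.
The Kummer injection $\Lambda/\ell\Lambda\to H^1(\Ubar,\cE[\ell])$ is therefore an isomorphism.

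Since $X_F$ has a rational point, \eqref{eq:Pic} says that $\Lambda^{G_\QQ}=H^1(\QQ,\Lambda)=0$.
Equivalently,
\begin{equation}\label{eq:Lambda}
(\Lambda/\ell\Lambda)^{G_\QQ}=0\quad\text{for every prime }\ell.
\end{equation}
As in \eqref{eq:HS}, it follows that $H^1(U,\cE[\ell])=0$ for every $\ell$.
The same holds for $\cE'$.

Finally, $\cE'[3]/\ker\psi$ embeds in $\cE[3]$ and so has no nonzero section.
Hence $H^1(U,\ker\psi)$ injects into $H^1(U,\cE'[3])=0$.
The argument for $\psi'$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:j0}]
Suppose that $\cE(\QQ)$ and $\cE'(\QQ)$ are both thin.
By Proposition~\ref{prop:thin} and Lemma~\ref{lem:j0}, there are a negligible set $T$ and a finite set $\Sigma$ of primes other than $3$ with the following property.
For $t\in U(\QQ)\setminus T$, the set
\begin{equation}\label{eq:cover}
E_t(\QQ)\setminus\Bigl(\psi(E'_t(\QQ))\cup\bigcup_{\ell\in\Sigma}\ell E_t(\QQ)\Bigr)
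\end{equation}
is finite, and so is the corresponding subset of $E'_t(\QQ)$.

By Diao's theorem and Lemma~\ref{lem:negligible}(3), we can choose such a $t$ with $W(E_t)=-1$.
Let $A$ and $A'$ be the quotients of $E_t(\QQ)$ and $E'_t(\QQ)$ by their torsion subgroups.
By hypothesis they are nonzero.
The composite of $\psi':A\to A'$ and $\psi:A'\to A$ is multiplication by $3$, so one of these maps is not surjective.
By symmetry we may assume that $\psi(A')\ne A$.

We have $3A\subset\psi(A')$.
By the Chinese remainder theorem, infinitely many elements of $A$ lie outside $\psi(A')$ and outside $\ell A$ for every $\ell\in\Sigma$.
This contradicts the finiteness of \eqref{eq:cover}.
\end{proof}

\begin{remark}
For every separable sextic $F_0$, condition \eqref{eq:Pic} holds for both surfaces when $F=cF_0$, for almost all integers $c$.
Indeed, almost all $c$ have $v_p(c)=1$ for some prime $p\ge5$ at which $\Pic X_{F_0,\overline\QQ}$ is unramified.
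An element of inertia at $p$ then acts as $\zeta$ on the lattices $\Lambda$ of $X_F$ and $X_{-27F}$.
Since $1-\zeta$ is a unit, \eqref{eq:Lambda} follows.
\end{remark}

\end{document}
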